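\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BS}{\mathbb{S}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\LR}{\mathrm{L}\mathcal{R}}
\newcommand{\FJ}{\mathcal{FJ}}
\newcommand{\Evc}{E_{\mathrm{vc}}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\Catp}{\mathrm{Cat}^{\mathrm{perf}}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}

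\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\def\Proof{\noindent{\bf Proof}\quad}
\def\qed{\hfill$\square$\smallskip}

\begin{document}

\title[Splittings over solvable groups]{The Isomorphism Conjecture in A-theory for groups that split over solvable subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Isomorphism Conjecture with finite wreath products and coefficients in stable $\infty$-categories, which contains the conjecture in Waldhausen's A-theory, is inherited by graphs of groups with locally virtually solvable edge groups and by extensions with locally virtually solvable kernel. In particular it holds for every group acting on a tree with virtually solvable stabilizers.
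\end{abstract}

\maketitle

\section{Introduction}

The Isomorphism Conjecture in A-theory was proved for virtually poly-$\BZ$-groups by Ullmann--Winges \cite{UW} and for hyperbolic and CAT(0) groups by Enkelmann--L\"uck--Pieper--Ullmann--Winges \cite{ELPUW}. Building on Wegner's work \cite{We}, Farrell--Wu \cite{FW} and independently Kasprowski--Ullmann--Wegner--Winges \cite{KUWW} proved it for solvable groups. Bunke--Kasprowski--Winges \cite{BKW} later extended all of these results to coefficients in $\infty$-categories. Much less is known about groups that are glued together along solvable subgroups. In K- and L-theory the conjecture holds for graphs of abelian groups by Gandini--Meinert--R\"uping \cite{GMR} and for graphs of virtually cyclic groups by Wu \cite{Wu}, who left graphs of virtually abelian groups open; see also \cite{Rou}. It passes from the vertex groups to a graph of groups if the edge groups are finite, by Bartels \cite{Ba}, or if the splitting is acylindrical, by Knopf \cite{Kn}. For homotopy K-theory, where there are no Nil-terms, no condition on the edge groups is needed \cite{BL}.

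We use the formulation of \cite{BKW}. Let $G$ be a group and $\Evc G$ its classifying space for the family of virtually cyclic subgroups. An idempotent complete stable $\infty$-category $\CA$ with $G$-action determines a $G$-homology theory $h^G_\CA$, whose value on $G/H$ is the non-connective K-theory spectrum of the homotopy orbits $\CA_{hH}$. The \emph{Isomorphism Conjecture with coefficients} says that the assembly map
\begin{equation}\label{assembly}
h^G_\CA(\Evc G)\longrightarrow h^G_\CA(\pt)
\end{equation}
is an equivalence for every $\CA$. We write $\FJ$ for the class of groups $G$ such that this holds for $G\wr F$ for all finite groups $F$. The A-theoretic assembly maps $H_n^G(\Evc G;\BA^{-\infty}_W)\to\pi_n\BA^{-\infty}(G\backslash W)$, for free $G$-CW-complexes $W$, are special cases of \eqref{assembly}, and so are the assembly maps for the K-theory of additive categories \cite[Section 1]{BKW}. Thus a group in $\FJ$ satisfies both of these conjectures, with coefficients and finite wreath products.

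Let $\CR$ be the class of groups having a (possibly transfinite) ascending series of normal subgroups with locally virtually polycyclic factors. Let $\LR$ be the class of groups whose finitely generated subgroups lie in $\CR$. It contains all locally virtually solvable groups and all hyperabelian groups. By \cite{HL} it also contains the elementary amenable groups of finite Hirsch length. Our main theorem is the following.

\begin{thm}\label{main}
Let $G$ act on a tree $T$ with vertex stabilizers in $\FJ$. Suppose that every bi-infinite geodesic in $T$ contains a finite segment whose pointwise stabilizer lies in $\LR$. Then $G\in\FJ$.

In particular, the fundamental group of a graph of groups lies in $\FJ$ if the vertex groups lie in $\FJ$ and the edge groups are locally virtually solvable.
\end{thm}

\begin{thm}\label{extension}
The class $\FJ$ contains $\LR$, and hence the fundamental group of every graph of groups in $\LR$. Moreover, let $N$ be a normal subgroup of $G$ with $G/N\in\FJ$. If $N$ lies in $\LR$, or more generally is the union of an ascending series of normal subgroups of $G$ with factors in $\LR$, then $G\in\FJ$.
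\end{thm}

\begin{rem}
To our knowledge Theorem \ref{main} is new already for amalgams of groups in $\FJ$ over an infinite cyclic subgroup. The case of graphs of virtually abelian groups settles the K-theoretic part of the question in \cite{Wu}. Other examples are $GL_2(\BQ[t])$ and the group of polynomial automorphisms of $\BQ^2$. By the theorems of Nagao and of Jung--van der Kulk, each is an amalgam of a subgroup of $GL_3(\BQ)$ and a solvable group.
\end{rem}

\begin{rem}
In K- and L-theory the conjecture is known for elementary amenable groups of finite Hirsch length, a result credited to Wu in \cite[Corollary 7.30]{GP}. Theorem \ref{extension} needs no bound on the Hirsch length or on the derived length. For instance, it applies to every (locally solvable)-by-cyclic group, such as $(\cdots\wr\BZ\wr\BZ\wr\cdots)\rtimes\BZ$. It does not give the conjecture for all elementary amenable groups, because we do not know how to extend the rank of Section \ref{section-rank} to that class. We also make no claim about L-theory.
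\end{rem}

The proof replaces a tree by a directed graph with a group action, and asks whether the assembly map is an equivalence with coefficients twisted by its path category. This is a form of Waldhausen's description of Nil-terms by tensor algebras \cite{Wa}; see Land--Tamme \cite{LT} for stable $\infty$-categories. The advantage of directed graphs is that vertices can be eliminated. This step is modelled on Lazard elimination in free algebras, and is related to the decompositions of Nil-groups by Davis--Khan--Ranicki \cite{DKR} and Vogel \cite{Vo}. We attach an ordinal rank to each finitely generated group in $\CR$ and eliminate all vertices and arrows whose stabilizers have less than maximal rank. The remaining stabilizers have commensurable polycyclic quotients. As in \cite{GMR}, commensurability yields a homomorphism to a rational affine group, and we use it to lower the rank. The theorem for solvable groups is an input, through Theorem \ref{known} below.

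Section \ref{section-pairs} develops the inheritance properties and the elimination. Section \ref{section-rank} constructs the rank and the homomorphism. Section \ref{section-proof} proves the two theorems. Throughout, K-theory may be replaced by any lax monoidal finitary localizing invariant with values in spectra.

\section{Farrell--Jones pairs}\label{section-pairs}

In this section we formulate the conjecture for a pair consisting of a group and a category on which it acts. We then reduce groups acting on trees to pairs that come from directed graphs.

\subsection{Assembly maps}
Let $\Catp$ be the $\infty$-category of small idempotent complete stable $\infty$-categories; see \cite{BGT,BCKW} for the standard facts recalled here. Its tensor product commutes with colimits in each variable. A \emph{$G$-category} is a functor $BG\to\Catp$. For a homomorphism $p\colon G'\to G$, restriction $p^*$ has a left adjoint $p_!$, and $p_!(\CA\otimes p^*\CB)\simeq p_!\CA\otimes\CB$. We omit restriction to a subgroup from the notation.

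A sequence of $G$-categories $\CB'\to\CB\to\CB''$ is a \emph{Karoubi sequence} if the first functor is fully faithful and $\CB''$ is the idempotent completion $\CB/\CB'$ of the Verdier quotient. Mapping spectra in the quotient are computed as follows. If $y\to\bar y$ is a map in $\Ind(\CB)$ with fiber in $\Ind(\CB')$, and $\bar y$ is right orthogonal to $\CB'$, then
\begin{equation}\label{quotient}
\map_{\CB/\CB'}(x,y)\simeq\map(x,\bar y).
\end{equation}
Tensor products and homotopy orbits preserve Karoubi sequences and filtered colimits. Non-connective K-theory $\mathbf K$ commutes with filtered colimits and takes Karoubi sequences to cofiber sequences.

For a small category $\CC$, let $\BS[\CC]$ be the category of compact presheaves of spectra on $\CC$. It is generated by the representable presheaves, with $\map(x,y)=\Sigma^\infty_+\CC(x,y)$. Put $\one=\BS[\pt]$. The functor $\BS[-]$ is left adjoint to the forgetful functor from $\Catp$ to $\infty$-categories. So it preserves colimits, and it takes the $\infty$-categorical localization at a set of morphisms to the quotient by the thick subcategory generated by their cofibers.

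The theory $h^G_\CA$ is the homotopy colimit preserving functor on $G$-CW-complexes with $h^G_\CA(Z)=\mathbf K((\CA\otimes\BS[Z])_{hG})$ for $G$-sets $Z$. There are natural equivalences
\begin{equation}\label{formulas}
h^G_\CA(X\times Z)\simeq h^G_{\CA\otimes\BS[Z]}(X),\qquad h^{G'}_{\CA'}(p^*X)\simeq h^G_{p_!\CA'}(X),
\end{equation}
since in each case the two sides agree on orbits and preserve homotopy colimits in $X$. The paper \cite{BKW} allows left-exact coefficients. This gives the same conjecture, because $\mathbf K$ factors through stabilization and idempotent completion, which commute with homotopy orbits.

\begin{thm}[{\cite[Theorem 1.7]{BKW}}]\label{known}
The class $\FJ$ contains the virtually solvable groups, the hyperbolic groups and the groups $GL_d(\BQ)$. It is closed under subgroups, finite index overgroups, finite products and filtered colimits. If $p\colon G\to Q$ is an epimorphism, $Q\in\FJ$, and $p^{-1}(C)\in\FJ$ for all cyclic $C\le Q$, then $G\in\FJ$.
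\end{thm}

We say that a pair $(G,\CB)$, where $\CB$ is a $G$-category, \emph{assembles} if $h^G_{\CA\otimes\CB}(\Evc G)\to h^G_{\CA\otimes\CB}(\pt)$ is an equivalence for every $G$-category $\CA$. The following lemma adapts the usual inheritance properties to pairs.

\begin{lem}\label{inherit}
\begin{enumerate}
\item If two terms of a Karoubi sequence of $G$-categories assemble, so does the third. Filtered colimits of $G$-categories that assemble also assemble.
\item If $(G,\CB)$ assembles, so does $(H,\CB\otimes\CC)$ for every $H\le G$ and every $H$-category $\CC$.
\item If $p\colon G'\to G$ is a homomorphism and $(G',\CB)$ assembles, so does $(G,p_!\CB)$.
\item Let $p\colon G\to Q$ be a homomorphism. Suppose that $(Q,\CC)$ assembles and that $(p^{-1}(V),\CB\otimes p^*\CC)$ assembles for every virtually cyclic $V\le Q$. Then $(G,\CB\otimes p^*\CC)$ assembles.
\item If $(G_1,\CB_1)$ and $(G_2,\CB_2)$ assemble, so does $(G_1\times G_2,\CB_1\otimes\CB_2)$.
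\end{enumerate}
\end{lem}

\Proof For fixed $X$ and $\CA$, the functor $\CB\mapsto h^G_{\CA\otimes\CB}(X)$ preserves filtered colimits and takes Karoubi sequences to cofiber sequences. This proves (i). Part (ii) follows from \eqref{formulas} and the projection formula, as $\Evc G$ restricts to a model for $\Evc H$.

For (iii), put $X=p^*\Evc G$. Virtually cyclic subgroups of $G'$ have contractible fixed sets in $X$, so $\Evc G'\times X\to\Evc G'$ is an equivariant homotopy equivalence. By \eqref{formulas} and induction over the cells of $X$, the projection $\Evc G'\times X\to X$ is an equivalence for $h^{G'}_{p^*\CA\otimes\CB}$. Hence so is $X\to\pt$. By \eqref{formulas}, this is the assembly map for $\CA\otimes p_!\CB$.

For (iv), put $X=p^*\Evc Q$ and $h=h^G_{\CA\otimes\CB\otimes p^*\CC}$. Again $\Evc G\times X\simeq\Evc G$. The isotropy groups of $X$ have the form $p^{-1}(V)$, so $h(\Evc G\times X)\to h(X)$ is an equivalence by induction over cells. Finally $h(X)\to h(\pt)$ is the assembly map of $Q$ for $p_!(\CA\otimes\CB)\otimes\CC$, which is an equivalence.

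For (v), apply (iv) to the two projections in turn. This reduces us to a product of two virtually cyclic groups, which lies in $\FJ$. \qed

\subsection{Finite wreath products}
Write $G^{[n]}=G^n\rtimes\Sigma_n$. If $\CB$ is a $G$-category, then $\CB^{\otimes n}$ is a $G^{[n]}$-category.

\begin{defn}
We call $(G,\CB)$ a \emph{Farrell--Jones pair} if $(G^{[n]},\CB^{\otimes n})$ assembles for all $n\ge1$.
\end{defn}

\begin{prop}\label{pairs}
\begin{enumerate}
\item $G\in\FJ$ if and only if $(G,\one)$ is a Farrell--Jones pair. In that case every $(G,\CB)$ is one.
\item If two terms of a Karoubi sequence of $G$-categories give Farrell--Jones pairs, so does the third. The property is also closed under filtered colimits and direct sums of $G$-categories.
\item If $p\colon G'\to G$ is a homomorphism and $(G',\CB)$ is a Farrell--Jones pair, so is $(G,p_!\CB)$.
\item Let $p\colon G\to Q$ be a homomorphism with $Q\in\FJ$. If $(p^{-1}(V),\CB)$ is a Farrell--Jones pair for every virtually cyclic $V\le Q$, so is $(G,\CB)$.
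\end{enumerate}
\end{prop}

\Proof (i) The group $G\wr F$ embeds in $G^{[\,|F|\,]}$, and $G^{[n]}$ embeds in the regular wreath product $G\wr\Sigma_n$. Now use Lemma \ref{inherit}(ii).

(ii) Tensor powers commute with filtered colimits, and direct sums are obtained from split Karoubi sequences and filtered colimits. So it suffices to consider a Karoubi sequence $\CB'\to\CB\to\CB''$. For $I\subset\{1,\dots,n\}$, let $\CB_I\subset\CB^{\otimes n}$ be the tensor product with $\CB'$ in the positions in $I$ and $\CB$ elsewhere. Let $\CQ_I$ be the tensor product with $\CB'$ in the positions in $I$ and $\CB''$ elsewhere. Let $\CF_k$ be the thick subcategory generated by the $\CB_I$ with $|I|=k$. This gives a $G^{[n]}$-invariant filtration $\CB^{\otimes n}=\CF_0\supset\dots\supset\CF_{n+1}=0$.

Applying $\CB\to\CB''$ in the positions outside $I$ kills $\CB_J$ unless $J\subset I$, and maps $\CB_I$ to $\CQ_I$. We obtain an equivariant functor
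\begin{equation}\label{layer}
\CF_k/\CF_{k+1}\longrightarrow\bigoplus_{|I|=k}\CQ_I
\end{equation}
whose image generates the target. To see that it is fully faithful, take pure tensors $x\in\CB_I$ and $y\in\CB_J$ with $|I|=|J|=k$. Let $L$ be the localization of $\Ind(\CB)$ away from $\Ind(\CB')$, and let $\bar y$ be obtained by applying $L$ to the factors of $y$ outside $J$. The fiber of $y\to\bar y$ lies in $\Ind(\CF_{k+1})$. The object $\bar y$ is right orthogonal to $\CF_{k+1}$, since a set with $k+1$ elements is not contained in $J$. By \eqref{quotient}, the mapping spectrum from $x$ to $y$ in the quotient is
\[
\bigotimes_{i\in J}\map(x_i,y_i)\otimes\bigotimes_{i\notin J}\map(x_i,Ly_i).
\]
It is zero if $I\ne J$, and it is the mapping spectrum in $\CQ_I$ if $I=J$. So \eqref{layer} is an equivalence.

Thus $\CF_k/\CF_{k+1}$ is induced from the pair $(G^{[k]}\times G^{[n-k]},\CB'^{\otimes k}\otimes\CB''^{\otimes(n-k)})$. Suppose two of $\CB',\CB,\CB''$ give Farrell--Jones pairs. We show by induction on $n$ that the $n$-th power of the third assembles. The layers with $0<k<n$ assemble by the induction hypothesis and Lemma \ref{inherit}(iii),(v). The other two layers are $\CB''^{\otimes n}$ and $\CB'^{\otimes n}$, so Lemma \ref{inherit}(i) completes the step.

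(iii) The tensor product commutes with colimits in each variable, so $(p_!\CB)^{\otimes n}\simeq(p^{[n]})_!(\CB^{\otimes n})$. Apply Lemma \ref{inherit}(iii).

(iv) We may assume that $p$ is onto. By Lemma \ref{inherit}(iv), it suffices to show that $\CB^{\otimes n}$ assembles over the preimage of each virtually cyclic $V\le Q^{[n]}$. View $Q^{[n]}$ as the automorphism group of a free right $Q$-set with $n$ orbits. Choose points $x_j$ such that the $x_jQ$ represent the $V$-orbits on the set of $Q$-orbits, and let $n_j$ be the sizes of these $V$-orbits. The group $V_j=\{q\in Q\mid x_jq\in Vx_j\}$ is a quotient of a subgroup of $V$, so it is virtually cyclic. In a $Q$-basis chosen inside $\bigcup_jVx_j$, the group $V$ lies in $\prod_jV_j^{[n_j]}$. Hence the preimage of $V$ is conjugate in $G^{[n]}$ to a subgroup of $\prod_jp^{-1}(V_j)^{[n_j]}$. Now apply Lemma \ref{inherit}(v),(ii). \qed

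\subsection{Quivers}
A \emph{$G$-quiver} $Y$ consists of $G$-sets $Y_0$ and $Y_1$ of vertices and arrows, with equivariant source and target maps $s,t\colon Y_1\to Y_0$. It is \emph{cofinite} if it has finitely many orbits of vertices and arrows. Let $PY$ be the category of directed paths in $Y$; it is also the free $\infty$-category on $Y$ \cite[Section 1.5.7]{Lu}. Put $\BS[Y]=\BS[PY]$. We call $Y$ \emph{good} if $(G,\BS[Y])$ is a Farrell--Jones pair. Since $\BS[Y]$ commutes with filtered colimits in $Y$, a filtered colimit of good $G$-quivers is good.

Let $U\subset Y_0$ be invariant. We write $Y\setminus U$ for the full subquiver on the other vertices. The \emph{first return quiver} $Y^U$ has vertex set $U$. Its arrows are the paths of positive length in $Y$ that have both endpoints, and no interior vertex, in $U$.

\begin{lem}[Elimination]\label{elimination}
If two of the quivers $Y^U$, $Y$, $Y\setminus U$ are good, so is the third.
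\end{lem}

\Proof The category $PY^U$ is the full subcategory of $PY$ on $U$, so $\BS[Y^U]\to\BS[Y]$ is fully faithful. By Proposition \ref{pairs}(ii), it suffices to show that the equivariant functor $\BS[Y\setminus U]\to\BS[Y]/\BS[Y^U]$ is an equivalence. Its image generates the target.

Let $y\notin U$ be a vertex. A path that ends at $y$ and meets $U$ factors uniquely at its last visit to $U$. So these paths form a subpresheaf of $PY(-,y)$ which is a disjoint union of presheaves represented by vertices in $U$. Let $\bar y$ be the cofiber of the corresponding map to $y$ in $\Ind(\BS[Y])$. Its value at $x$ is $\Sigma^\infty_+$ of the set of paths from $x$ to $y$ that avoid $U$. In particular $\bar y$ vanishes on $U$. Full faithfulness now follows from \eqref{quotient}. \qed

The \emph{subdivision} $Y^{\sd}$ has vertex set $Y_0\sqcup Y_1$, and arrows $s(a)\to a$ and $a\to t(a)$ for each $a\in Y_1$. The \emph{line quiver} $Y'$ has the arrows of $Y$ as vertices and the paths of length two as arrows.

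\begin{lem}\label{moves}
Let $Y$ be a $G$-quiver with vertex stabilizers in $\FJ$.
\begin{enumerate}
\item If there is a $G$-invariant function $\eta\colon Y_0\to\BZ$ that increases strictly along arrows, then $Y$ is good.
\item If one of $Y$, $Y^{\sd}$, $Y'$ is good, so are the other two.
\end{enumerate}
\end{lem}

\Proof If $Y$ has no arrows, then $\BS[Y]$ is a direct sum of categories induced from pairs $(G_v,\one)$, and $Y$ is good by Proposition \ref{pairs}. In (i), the first return quiver of a level set of $\eta$ has no arrows. So Lemma \ref{elimination} and induction show that the full subquiver on $\{|\eta|\le m\}$ is good for each $m$. The union of these is $Y$.

In (ii), the first return quivers of $Y_0$ and $Y_1$ in $Y^{\sd}$ are $Y$ and $Y'$. In both cases the complement has no arrows and has stabilizers in $\FJ$. Apply Lemma \ref{elimination}. \qed

\begin{lem}\label{cover}
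Let $Y$ be a $G$-quiver. For each component of $G\backslash Y$ there are a group $\tilde G$ and a $\tilde G$-quiver $\tilde Y$, whose underlying graph is a tree, with the following properties. The quotient $\tilde G\backslash\tilde Y$ is the given component, and the stabilizers in $\tilde Y$ are isomorphic to the corresponding stabilizers in $Y$. If all the $\tilde Y$ are good, so is $Y$.
\end{lem}

\Proof By passing to direct summands of $\BS[Y]$, we may assume that $G\backslash Y$ is connected. Let $\tilde Y$ be the universal cover of a component of $Y$. Let $\tilde G$ be the group of pairs $(g,\tilde g)$, where $g\in G$ preserves this component and $\tilde g$ is a lift of its action to $\tilde Y$. Put $p(g,\tilde g)=g$. The kernel of $p$ is the deck group, which gives the assertions on quotient and stabilizers. It also shows that $\tilde G$ acts freely on $G\times\tilde Y$, with quotient $Y$. By unique path lifting, the nerve of $PY$ is the quotient of the nerve of $G\times P\tilde Y$ by this free action, so it is the homotopy quotient. Therefore $\BS[Y]\simeq p_!\BS[\tilde Y]$, and Proposition \ref{pairs}(iii) applies. \qed

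\subsection{Groups acting on trees}
For an oriented edge $e$ of a tree $T$, let $o(e)$ and $t(e)$ be its origin and terminus, and let $|e|$ be the underlying unoriented edge. Let $Y(T)$ be the quiver whose vertices are the oriented edges, with one arrow $f\to e$ whenever $t(f)=o(e)$ and $|f|\ne|e|$. Its directed paths are the oriented geodesic segments in $T$ of positive length. The next proposition is our substitute for Waldhausen's splitting theorem \cite{Wa}.

\begin{prop}\label{tree}
Let $G$ act on a tree $T$ with vertex stabilizers in $\FJ$. If $Y(T)$ is good, then $G\in\FJ$.
\end{prop}

\Proof Write $Y=Y(T)$. We use two more $G$-quivers. The vertices of $B$ are the vertices and the unoriented edges of $T$, and there is an arrow $|e|\to o(e)$ for each oriented edge $e$. The quiver $Y^+$ has vertex set $Y_0\times\{0,1\}$. It has an arrow $(e,0)\to(e,1)$ for each $e$, and an arrow $(f,0)\to(e,1)$ for each arrow $f\to e$ of $Y$. All stabilizers lie in $\FJ$ by Theorem \ref{known}, so $B$ and $Y^+$ are good by Lemma \ref{moves}(i).

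Let $b_e\in\BS[Y^+]$ be the cofiber of $(e,0)\to(e,1)$, and let $c_e\in\BS[B]$ be the cofiber of $|e|\to o(e)$. Let $\CK^+$ and $\CK$ be the thick subcategories generated by the $b_e$ and by the $c_e$. The arrows $(e,0)\to(e,1)$ are pairwise disjoint, and collapsing them turns $Y^+$ into $Y$. So inverting them turns the free $\infty$-category on $Y^+$ into the one on $Y$. Inverting all arrows of $B$ gives the contractible space $T$. Thus we have Karoubi sequences of $G$-categories
\begin{equation}\label{two-sequences}
\CK^+\to\BS[Y^+]\to\BS[Y],\qquad\CK\to\BS[B]\to\one.
\end{equation}

The rule $(e,0)\mapsto|e|$, $(e,1)\mapsto o(e)$ defines an equivariant map $Y^+\to B$. The induced functor sends $b_e$ to $c_e$. We claim that it is an equivalence $\CK^+\to\CK$. It suffices to compare the mapping spectra
\[
\map(b_f,b_e)=\mathrm{fib}\big(b_e(f,1)\to b_e(f,0)\big),\qquad
\map(c_f,c_e)=\mathrm{fib}\big(c_e(o(f))\to c_e(|f|)\big).
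\]
The presheaf $b_e$ has value $\BS$ at $(e,1)$ and at the $(f,0)$ with $f\to e$, and vanishes elsewhere. The presheaf $c_e$ has value $\BS$ at $o(e)$ and at the edges other than $|e|$ that contain $o(e)$, with identity maps between these values, and vanishes elsewhere. There are three cases.
\begin{itemize}
\item If $f=e$, both spectra are the fiber of $\BS\to0$.
\item If there is an arrow $f\to e$, both are the fiber of $0\to\BS$.
\item Otherwise the first is the fiber of $0\to0$. The second is the fiber of the identity of $\BS$ if $o(f)=o(e)$, and of $0\to0$ if not. So both vanish.
\end{itemize}
In the first two cases each copy of $\BS$ is indexed by a single path, and $Y^+\to B$ takes the path in $Y^+$ to the path in $B$. This proves the claim.

By Proposition \ref{pairs}(ii) and \eqref{two-sequences}, first $\CK^+\simeq\CK$ and then $\one$ give Farrell--Jones pairs. Hence $G\in\FJ$. \qed

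\section{Ranks and characters}\label{section-rank}

In this section we define a rank for the finitely generated groups in $\CR$. We show that a graph of groups of constant rank has a useful rational representation.

\subsection{The upper radical series}
Let $\CP$ be the class of locally virtually polycyclic groups. It is closed under subgroups and quotients. The following lemma is due to Baer; we recall the proof, which is that of the Hirsch--Plotkin theorem.

\begin{lem}\label{radical}
Every group $H$ has a largest normal subgroup $\rho(H)$ in $\CP$.
\end{lem}

\Proof Since $\CP$ is closed under directed unions, it suffices to show that $MN\in\CP$ for normal subgroups $M,N\in\CP$. Let $A\le M$ and $B\le N$ have finite generating sets, and let $C\subset M\cap N$ be the set of commutators of a generator of $A$ with a generator of $B$. The group $C^A$ generated by the $A$-conjugates of $C$ lies in the virtually polycyclic group $\langle A,C\rangle\le M$. So it is a finitely generated subgroup of $M\cap N$. In the same way $(C^A)^B\le\langle C^A,B\rangle\le N$ is a finitely generated subgroup of $M\cap N$. It equals $[A,B]$ by \cite[5.1.7]{Rob}. Hence $A[A,B]\le M$ is virtually polycyclic. It is normal in $\langle A,B\rangle$, and the quotient is an image of $B$. So $\langle A,B\rangle$ is virtually polycyclic. \qed

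Define characteristic subgroups $\rho_\alpha(H)$ by $\rho_0(H)=1$ and $\rho_{\alpha+1}(H)/\rho_\alpha(H)=\rho(H/\rho_\alpha(H))$, taking unions at limit ordinals. By transfinite induction, the $\alpha$-th term of any ascending normal series with factors in $\CP$ is contained in $\rho_\alpha(H)$. Therefore $H\in\CR$ if and only if $\rho_\alpha(H)=H$ for some $\alpha$. Also
\begin{equation}\label{monotone}
A\cap\rho_\alpha(H)\le\rho_\alpha(A)\qquad\text{for all }A\le H.
\end{equation}
In particular $\CR$ and $\LR$ are closed under subgroups.

\begin{defn}
Let $H\in\CR$ be finitely generated. Let $\alpha$ be the least ordinal such that $\bar H=H/\rho_\alpha(H)$ is virtually polycyclic, and let $r$ be the Hirsch length of $\bar H$. The \emph{rank} of $H$ is $\rk H=(\alpha,r)$. We order ranks lexicographically; this is a well-ordering.
\end{defn}

The groups of rank $(0,0)$ are the finite groups.

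\begin{lem}\label{rank}
Let $H\in\CR$ and $A\le H$ be finitely generated, and let $\hat A$ be the image of $A$ in $\bar H$.
\begin{enumerate}
\item If $H$ is infinite, so is $\bar H$.
\item $\rk A\le\rk H$. If equality holds, then $\hat A$ has finite index in $\bar H$, and $A\to\bar A$ factors through an epimorphism $\hat A\to\bar A$ with finite kernel.
\end{enumerate}
\end{lem}

\Proof Let $\rk H=(\alpha,r)$. Suppose that $\bar H$ is finite, so that $\rho_\alpha(H)$ is finitely generated. If $\alpha$ is a limit ordinal, then $\rho_\alpha(H)=\rho_\beta(H)$ for some $\beta<\alpha$. If $\alpha=\beta+1$, then $\rho_\alpha(H)/\rho_\beta(H)$ is virtually polycyclic. In both cases $H/\rho_\beta(H)$ is virtually polycyclic, contrary to the choice of $\alpha$. So $\alpha=0$ and $H$ is finite. This proves (i).

By \eqref{monotone}, $A/\rho_\alpha(A)$ is a quotient of $\hat A$. So it is virtually polycyclic of Hirsch length at most $r$, and $\rk A\le\rk H$. If equality holds, then $\bar A=A/\rho_\alpha(A)$, and the groups $\bar A$, $\hat A$ and $\bar H$ have the same Hirsch length. This gives (ii). \qed

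\subsection{Virtual characters}
For a group $H$, let $\Xi(H)$ be the colimit of the spaces $\Hom(H_0,\BQ)$ over the finite index subgroups $H_0\le H$. The maps in this system are injective. The functor $\Xi$ is contravariant. It takes inclusions of finite index, and epimorphisms with finite kernel, to isomorphisms. If $H$ is virtually polycyclic, the dimension of $\Xi(H)$ is at most the Hirsch length. It is positive if $H$ is infinite, because $H$ then has a non-trivial poly-$\BZ$ subgroup of finite index.

Let $H\in\CR$ be finitely generated and infinite. Let $\Xi_0(H)\cong\Xi(\bar H)$ be the image of $\Xi(\bar H)$ in $\Xi(H)$, and let $M(H)$ be its dual space. By Lemma \ref{rank}(i), $M(H)$ is a non-zero finite dimensional $\BQ$-vector space, on which $H$ acts through conjugation. Choose a normal subgroup $H_0$ of finite index on which all elements of $\Xi_0(H)$ are defined. Then $H_0$ acts trivially on $M(H)$. Evaluation is an $H$-equivariant homomorphism $\ev\colon H_0\to M(H)$ whose image spans $M(H)$. Since the coefficients are rational, restriction is an isomorphism
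\[
H^1(H;M(H))\longrightarrow\Hom(H_0,M(H))^{H}.
\]
So there is a unique class $c(H)\in H^1(H;M(H))$ restricting to $\ev$. It does not depend on $H_0$, and the pair $(M(H),c(H))$ is natural under isomorphisms of groups.

Now let $A\le H$ be finitely generated with $\rk A=\rk H$. By Lemma \ref{rank}(ii), restriction maps $\Xi_0(H)$ isomorphically onto $\Xi_0(A)$. Dually we get an isomorphism of $A$-modules
\begin{equation}\label{identify}
M(A)\cong M(H),\qquad\text{under which }c(H)|_A=c(A).
\end{equation}
Indeed, both classes restrict to evaluation on a finite index subgroup of $A$, and restriction to such a subgroup is injective.

\begin{prop}\label{affine}
Let $G$ act on a tree without inversions. Suppose that all vertex and edge stabilizers are finitely generated groups in $\CR$ of the same rank $\tau\ne(0,0)$. Then there is a homomorphism $q\colon G\to GL_d(\BQ)$, for some $d$, such that every finitely generated subgroup $A$ of a vertex stabilizer with $q(A)$ finite has $\rk A<\tau$.
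\end{prop}

\Proof For each edge $e$ and each endpoint $v$ of $e$, \eqref{identify} gives an isomorphism $M(G_e)\cong M(G_v)$. Since there are no cycles, these isomorphisms identify all the spaces with a single space $M$. The conjugation isomorphisms $G_v\to G_{gv}$ define a linear action of $G$ on $M$, which restricts to the given action of each $G_v$ on $M(G_v)$. Consider the Mayer--Vietoris sequence \cite[VII.9]{Br}
\[
H^1(G;M)\longrightarrow\prod_vH^1(G_v;M)\longrightarrow\prod_eH^1(G_e;M),
\]
where $v$ and $e$ run over orbit representatives. The classes $c(G_v)$ are compatible with conjugation, and by \eqref{identify} they agree on edge stabilizers. So some class $c\in H^1(G;M)$ restricts to $c(G_v)$ for every vertex $v$. A cocycle representing $c$ defines a homomorphism
\[
q\colon G\to M\rtimes GL(M)\le GL_{\dim M+1}(\BQ).
\]
Let $A\le G_v$ be finitely generated of rank $\tau$. Then $c$ restricts to $c(A)$. A finite index subgroup of $A$ acts trivially on $M$, and on it the cocycle is the non-zero homomorphism $\ev$. So $q(A)$ is infinite. By Lemma \ref{rank}(ii), this proves the proposition. \qed

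\section{Proof of the main theorem}\label{section-proof}

We first treat quivers whose stabilizers all lie in $\LR$. Call a class of groups $\CX$ \emph{admissible} if it is closed under subgroups and, for every group $G$, every $G$-quiver with vertex stabilizers in $\CX$ is good.

\begin{lem}\label{admissible}
If $\CX$ is admissible, then every group acting on a tree with vertex stabilizers in $\CX$ lies in $\FJ$. In particular $\CX\subset\FJ$.
\end{lem}

\Proof The quiver with one vertex and no arrows shows that $\CX\subset\FJ$. The vertex stabilizers of $Y(T)$ are subgroups of those of $T$, so Proposition \ref{tree} gives the general statement. \qed

\begin{prop}\label{key}
The class $\LR$ is admissible.
\end{prop}

\Proof A $G$-quiver $Y$ is a set-valued functor on a small category, so it is a filtered colimit of finitely presented $G$-quivers. These are cofinite and have finitely generated vertex and arrow stabilizers. As they map equivariantly to $Y$, their stabilizers are subgroups of vertex stabilizers of $Y$. It therefore suffices to prove the following statement for every $\tau$.

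\smallskip
$(*_\tau)$\quad Every cofinite $G$-quiver $Y$ whose vertex and arrow stabilizers are finitely generated groups in $\CR$ of rank at most $\tau$ is good.
\smallskip

We use transfinite induction on $\tau$, for all groups $G$ at once. If $\tau=(0,0)$, the stabilizers are finite. By Lemma \ref{cover} we may assume that $Y$ is a tree. Then $G$ is hyperbolic, and $Y$ is good by Proposition \ref{pairs}(i).

Let $\tau>(0,0)$. Let $\CX$ be the class of groups whose finitely generated subgroups all lie in $\CR$ and have rank less than $\tau$. By the induction hypothesis and the colimit argument above, $\CX$ is admissible.

\smallskip
\emph{Step 1: the stabilizers lie in $\FJ$.} Those of rank less than $\tau$ lie in $\CX$. Let $H$ have rank $\tau$. The group $\bar H$ lies in $\FJ$, and it is infinite by Lemma \ref{rank}(i). By Lemma \ref{rank}(ii), the preimage in $H$ of a finite subgroup of $\bar H$ lies in $\CX$. The preimage of an infinite cyclic subgroup acts on a line, with every vertex stabilizer equal to the kernel of $H\to\bar H$. So both kinds of preimage lie in $\FJ$ by Lemma \ref{admissible}. Theorem \ref{known} gives $H\in\FJ$.

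\smallskip
\emph{Step 2: reduction to constant rank.} Let $Y_\tau$ consist of the vertices and arrows of $Y$ whose stabilizers have rank exactly $\tau$. By Lemma \ref{rank}(ii) it is a subquiver. Let $U$ be the set of vertices of $Y^{\sd}$ whose stabilizers have rank less than $\tau$. The first return quiver $(Y^{\sd})^U$ is good because $\CX$ is admissible, and $Y^{\sd}\setminus U=(Y_\tau)^{\sd}$. By Step 1 and Lemmas \ref{elimination} and \ref{moves}(ii), $Y$ is good if $Y_\tau$ is good. Using Lemma \ref{cover}, we may now assume that the underlying graph of $Y$ is a tree, and that all vertex and arrow stabilizers have rank $\tau$.

\smallskip
\emph{Step 3: lowering the rank.} Since $Y$ is a tree, there is a function $\eta\colon Y_0\to\BZ$ with $\eta(t(a))=\eta(s(a))+1$ for all arrows $a$. It is unique up to a constant. Hence there is a homomorphism $\ell\colon G\to\BZ$ with $\eta(gv)=\eta(v)+\ell(g)$, and $\ell$ vanishes on vertex stabilizers. With $q$ as in Proposition \ref{affine}, put
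\[
p=(q,\ell)\colon G\longrightarrow GL_d(\BQ)\times\BZ.
\]
The target lies in $\FJ$. By Proposition \ref{pairs}(iv), it suffices to show that $Y$ is good as a $p^{-1}(V)$-quiver for every virtually cyclic subgroup $V$ of the target.

If $V\le GL_d(\BQ)\times0$, then $p^{-1}(V)$ preserves $\eta$, and we conclude by Step 1 and Lemma \ref{moves}(i). Otherwise $V$ has infinite image in $\BZ$, so $V\cap(GL_d(\BQ)\times0)$ is finite. Each vertex stabilizer of $p^{-1}(V)$ is mapped by $p$ into this finite group. By Proposition \ref{affine} it lies in $\CX$. Since $\CX$ is admissible, this proves $(*_\tau)$. \qed

\noindent{\bf Proof of Theorem \ref{main}}\quad By Proposition \ref{tree}, it suffices to show that $Y=Y(T)$ is good. Suppose that it is not. Let $Y^{(m)}$ be the $m$-fold iterated line quiver of $Y$. Its vertices are the oriented geodesic segments of $T$ with $m+1$ edges. Their stabilizers are the pointwise stabilizers of these segments, and lie in $\FJ$.

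We construct invariant cofinite subquivers $Z_n\subset Y^{(2n)}$, for $n\ge0$, which are not good and have no vertex stabilizer in $\LR$. Start with $Z=Y$ if $n=0$, and with the twofold line quiver $Z=Z_{n-1}''$ if $n>0$. By assumption or by Lemma \ref{moves}(ii), $Z$ is not good. Let $U$ be the set of vertices of $Z$ with stabilizer in $\LR$. The quiver $Z^U$ is good by Proposition \ref{key}, so $Z\setminus U$ is not good by Lemma \ref{elimination}. As $Z\setminus U$ is the directed union of its invariant cofinite subquivers, one of these is not good. We take it as $Z_n$.

Each $Z_n$ is non-empty. Removing the first and the last edge of a segment maps the vertices of $Z_n$ equivariantly to those of $Z_{n-1}$. So the sets of vertex orbits form an inverse system of non-empty finite sets, and there is a compatible sequence of orbits. We choose representatives $\sigma_n$ inductively, so that $\sigma_{n-1}$ is obtained from $\sigma_n$ by removing its first and last edge. The union of the $\sigma_n$ is a bi-infinite geodesic. By hypothesis it contains a finite segment with pointwise stabilizer in $\LR$. This segment lies in some $\sigma_n$, so the stabilizer of $\sigma_n$ lies in $\LR$. This contradicts the choice of $Z_n$. \qed

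\noindent{\bf Proof of Theorem \ref{extension}}\quad The first assertion follows from Proposition \ref{key} and Lemma \ref{admissible}. Next suppose that $N\in\LR$ and $G/N\in\FJ$. The preimage of a finite cyclic subgroup of $G/N$ contains $N$ with finite index. The preimage of an infinite cyclic subgroup acts on a line with vertex stabilizers equal to $N$. Both lie in $\FJ$, so $G\in\FJ$ by Theorem \ref{known}.

In general, let $(N_\alpha)_{\alpha\le\lambda}$ be the given series, with $N_0=1$, $N_\lambda=N$ and unions at limit ordinals. We use induction on $\lambda$, for all $G$ at once; the case $\lambda=0$ is trivial. If $\lambda=\mu+1$, then $G/N_\mu\in\FJ$ by the case just proved, and the induction hypothesis applies to $N_\mu$. If $\lambda$ is a limit ordinal, then by Theorem \ref{known} it suffices to show that $N\langle g\rangle\in\FJ$ for every $g\in G$. This group is the directed union of the groups $N_\alpha\langle g\rangle$ with $\alpha<\lambda$. Each of them is cyclic modulo $N_\alpha$, so it lies in $\FJ$ by the induction hypothesis. \qed

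\end{document}
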